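\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,natbib,booktabs,algorithm,algpseudocode}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lx}{\lessapprox}
\newcommand{\gx}{\gtrapprox}
\DeclareMathOperator{\avg}{avg}

\title{Clustered designs and the discrepancy of smooth convex bodies in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study how evenly $N$ points can be distributed with respect to all convex bodies in $\R^d$ that have positive curvature and a $C^\alpha$ boundary, where $\alpha>\max(2,d-1)$. For well-spread point sets we determine the optimal exponent of the discrepancy in every dimension: it is $\alpha(d-1)/(2(d\alpha-d+1))$. We prove that this is also the unrestricted optimum if and only if $d\le3$. From dimension four onwards, a design made of small clusters beats every well-spread set by a power of $N$. For arbitrary point sets we obtain, in every dimension, a lower bound that exceeds the classical bounds of Beck and Schmidt by a power of $N$. For $d\ge4$ a gap remains between our unrestricted upper and lower exponents.
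\end{abstract}

\section{Introduction}

The volume of a region is often estimated by counting the design points that fall in it. If the region is not known in advance, one design has to serve a whole class of regions. Its worst error over that class is its discrepancy.

For the class of all convex sets the optimal exponent is known. \citet{S75} proved the lower bound $N^{(d-1)/(d+1)}$, and \citet{St77} and \citet{B88} matched it up to logarithms. Schmidt's method is to add or remove small caps. For boundaries of class $C^\alpha$ it gives $N^{(d-1)/(\alpha+d-1)}$.

The exponent is also known when the class consists of the similar copies of one smooth convex body. It is then $1/2-1/(2d)$, by the Fourier method of \citet{B87}; see \citet{BC87}. Recent work has extended this method to rough sets \citep{BCT23} and has examined the effect of the shape of the body \citep{Be26}.

The classes of sets with $C^\alpha$ boundary, familiar from empirical process theory \citep{D74}, lie between these two cases. Here two questions arise. Is the larger of the two classical lower bounds sharp? Can one restrict attention to well-spread designs, such as square grids and jittered grids?

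In this paper we answer both questions in every dimension. The lower bounds come from viewing the error in a thin cap as a wave, with the curvature matrix of the cap in the role of time. Since this matrix has $d-1$ independent diagonal entries, the $(2+1)$-dimensional cone estimate of \citet{GWZ20} is enough for all $d$.

Our contributions are the following.
\begin{enumerate}
\item We find the exact exponent for well-spread designs in every dimension.
\item We construct clustered designs with a strictly smaller exponent for every $d\ge4$.
\item We prove a lower bound for all designs that improves both classical bounds by a power of $N$. It shows that clustering cannot lower the exponent when $d\le3$.
\end{enumerate}

Section~\ref{sec:method} gives the definitions, the results and the construction. Section~\ref{sec:ex} compares the exponents, and Section~\ref{sec:final} concludes. The proofs are in the appendices.

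\section{Methodology}\label{sec:method}

Fix $d\ge2$, write $n=d-1$, and fix $\alpha>\max(2,n)$. Let $\mathcal K$ be the class of convex bodies in $\R^d$ with the following two properties. All principal curvatures are at least $1/B$. Near each of its points, the boundary is the graph of a function of $C^\alpha$ norm at most $B$ over the ball of radius $1/B$ in the tangent plane. Here $B$ is any fixed constant that is large enough in terms of $d$ and $\alpha$.

A design $P$ is a multiset of $N\ge2$ points in $\R^d/\Z^d$, extended periodically to $\R^d$. Its discrepancy is
\[
\Delta(P)=\sup_{K\in\mathcal K}|\nu(K)|,\qquad \nu(K)=\#(P\cap K)-N|K|.
\]
Sums over $p\in P$ run over one period unless they are convolutions.

\begin{definition}[Well-spread design]
A design is \emph{well spread}, with constant $C_*$, if every ball of radius $N^{-1/d}$ contains at most $C_*$ of its points.
\end{definition}

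All our exponents are values of the decreasing function
\[
\gamma(w)=\frac12-\frac{\alpha-n}{2(d\alpha-w)} .
\]
Beck's exponent is $\gamma(dn)$ and Schmidt's is $\gamma(n\alpha-n)$. Implied constants may depend on $d,\alpha,B,C_*$ and on the small exponents called $\varepsilon$ and $\eta$, but never on $N$ or $P$.

\begin{theorem}[Well-spread designs]\label{thm:spread}
For every $\varepsilon>0$, all well-spread designs satisfy
\[
\Delta(P)\gtrsim N^{\gamma(n)-\varepsilon},\qquad \gamma(n)=\frac{n\alpha}{2(d\alpha-n)}.
\]
For every $N$ there is a well-spread design, with $C_*$ depending only on $d$, such that $\Delta(P)\lesssim N^{\gamma(n)}(\log N)^{d+2}$.
\end{theorem}

\begin{theorem}[Arbitrary designs]\label{thm:all}
Let $w_1=\max(n,n^2/2)$ and $w_2=\max(n,2n-2)$. For every $\varepsilon>0$,
\[
N^{\gamma(w_1)-\varepsilon}\lesssim\inf_P\Delta(P)\lesssim N^{\gamma(w_2)}(\log N)^{d+2}.
\]
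\end{theorem}

The upper bounds are proved in Appendix~\ref{app:upper} and the lower bounds in Appendix~\ref{app:lower}. Since $w_1<dn$ and $w_1<n\alpha-n$, neither classical bound is sharp. Moreover, $w_1=w_2=n$ for $n\le2$, while $w_2>n$ for $n\ge3$. This answers the second question.

\begin{corollary}
Well-spread designs attain the optimal discrepancy up to a factor $N^{o(1)}$ if and only if $d\le3$.
\end{corollary}

\subsection{Algorithm}

Algorithm~\ref{alg} places a small cube at each point of a grid and fills it with a randomly shifted lattice rule. All cubes use the same rule.

\begin{algorithm}[H]
\caption{Clustered design}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Input:} a large $N$, and either $w=n$, or $w=2n-2$ with $n\ge3$.
\State Put $\delta=N^{-\alpha/(d\alpha-w)}$ and $s=\delta^{1/\alpha}$.
\State If $w=n$, put $M=1$. Otherwise take a prime $M\in[1/(2s),1/s]$.
\State Put $\rho=M\delta$ and $q=\lfloor(N/M)^{1/d}\rfloor$.
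\State Draw $z$ uniformly from $\{0,\dots,M-1\}^d$.
\For{$x\in q^{-1}\Z^d/\Z^d$}
\State Draw $U_x$ uniformly from $[0,1)^d$, independently of all other draws.
\State Select the points $x+\rho\,((jz/M+U_x)\bmod1)$, $j=0,\dots,M-1$.
\EndFor
\end{algorithmic}
\end{algorithm}

We will see that the random part of the error is at most $(N\delta^{1-n/\alpha})^{1/2}$ up to logarithms, for both choices of $M$. The systematic part is $O(M^{1-n/2}\delta^{-n/2})$. This bound decreases with $M$ exactly when $d\ge4$.

\section{Examples}\label{sec:ex}

\begin{example}[Comparison of exponents]
Table~\ref{tab} evaluates the bounds in four cases.
\begin{table}[htb!]
\centering
\caption{Exponents of $N$. The columns ``Lower'' and ``Upper'' refer to Theorem~\ref{thm:all}, and the last column to Theorem~\ref{thm:spread}.}\label{tab}
\begin{tabular}{rr rr rr r}
\toprule
$d$&$\alpha$&Beck&Schmidt&Lower&Upper&Well spread\\
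\midrule
2&3&0.2500&0.2500&0.3000&0.3000&0.3000\\
3&3&0.3333&0.4000&0.4286&0.4286&0.4286\\
4&5&0.3750&0.3750&0.4355&0.4375&0.4412\\
6&10&0.4167&0.3333&0.4474&0.4519&0.4545\\
\bottomrule
\end{tabular}
\end{table}
\end{example}

\begin{example}[Lattice points]
Apply Theorem~\ref{thm:spread} to the grid $R^{-1}\Z^d$. For every integer $R\ge2$ there is a body $K\in\mathcal K$ with
\[
\big|\#(RK\cap\Z^d)-R^d|K|\big|\gtrsim R^{d\gamma(n)-\varepsilon}.
\]
\end{example}

\section{Final remarks}\label{sec:final}

Spreading the points and minimizing the discrepancy are compatible goals for smooth convex bodies in dimensions two and three. In all higher dimensions they conflict, and insisting on spread costs a power of $N$.

We have not determined the unrestricted exponent for $d\ge4$. Theorem~\ref{thm:all} confines it to the interval from $\gamma(n^2/2)$ to $\gamma(2n-2)$, and we do not claim that either end is sharp. Designs with several nested levels of clusters are natural candidates for improving the upper bound.

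\appendix

\section{Proof of the upper bounds}\label{app:upper}

We analyse the output of Algorithm~\ref{alg}, which has $N'=Mq^d$ points, with $\nu$ normalized by $N'$. Put $\Gamma=N^{\gamma(w)}=(N\delta s^{-n})^{1/2}$. Using $N\delta=\delta^{-n+w/\alpha}$, one checks for both choices of $w$ and large $N$ that
\begin{equation}\label{eq:par}
\rho s\le\delta,\quad \rho\le s^2,\quad \rho\le1/q,\quad \rho^{-n/2}\lesssim N\delta,\quad M\rho^{-n/2}\asymp\Gamma .
\end{equation}

\paragraph{The mean.} This step is the classical smoothing argument of \citet{H50}. Uniformly in $K\in\mathcal K$,
\[
|\widehat{1_K}(\xi)|\lesssim|\xi|^{-(d+1)/2}.
\]
Our smoothness suffices for this estimate. The divergence theorem gives $|\xi|^{-1}$ times a boundary integral. The part within $|\xi|^{-1/2}$ of the two stationary points is $O(|\xi|^{-n/2})$. On the part at distance about $r\ge|\xi|^{-1/2}$, rescale by $r$ and use the phase as a coordinate. The amplitude is then bounded in $C^{\alpha-1}$, so this part is $O(r^n(|\xi|r^2)^{1-\alpha})$. Since $\alpha-1>n/2$, the dyadic sum is $O(|\xi|^{-n/2})$.

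Given $z$, each point is uniform in its cube. By Poisson summation,
\begin{equation}\label{eq:mean}
|E_U\,\nu(K)|\lesssim N'\sum_{k\in q\Z^d\setminus0}|k|^{-(d+1)/2}\prod_i(1+\rho|k_i|)^{-1}\lesssim M\rho^{-n/2}\asymp\Gamma.
\end{equation}

\paragraph{One cluster.} For a unit vector $\omega$, consider the polytopes $F$ cut from $[0,1)^d$ by half-spaces with normal $\omega$. Put
\[
V(\omega)=1+\sup_{U,F}\big|\#\{0\le j<M:(jz/M+U)\bmod1\in F\}-M|F|\big|.
\]
We claim that $E_zV(\omega)\lesssim(\log N)^d$; compare \citet{CGT11}. This is trivial for $M=1$.

Otherwise, move the facets of $F$ outwards or inwards by $1/M$ and mollify at scale $1/M$. This gives a majorant and a minorant of $1_F$ with integrals $|F|+O(1/M)$. Apply the divergence theorem along each flag of faces. The Fourier transforms of the moved polytopes are then bounded by a constant times
\[
\Psi(k)=\sum\prod_{i=1}^d(1+|k\cdot v_i|)^{-1},
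\]
where the sum is over $O(1)$ orthonormal bases $(v_i)$ that depend only on $\omega$. Hence
\[
V(\omega)\lesssim1+M\sum_{k\ne0,\ M\mid k\cdot z}\Psi(k)(1+|k|/M)^{-2d}.
\]
The terms with $k\in M\Z^d$ contribute $O(1)$. Any other $k$ occurs with probability $1/M$, and the claim follows.

\paragraph{The number of clusters near the boundary.} Let $\mathcal A$ and $\mathcal B$ be maximal subsets of the unit sphere that are $s$-separated and $\sqrt\rho$-separated, respectively. For $v\in\mathcal B$, let $J(v)$ count the $x\in q^{-1}\Z^d$ with $|x|\le C\sqrt\rho$ and $|x\cdot v|\le C\rho$.

The part of $\partial K$ with normal within $\sqrt\rho$ of $v$ has diameter $O(\sqrt\rho)$ and height $O(\rho)$. So at most $J(v)$ cubes come within $O(\rho)$ of it. For $\omega\in\mathcal A$ put $N_\omega=\sum_{|v-\omega|\le Cs}J(v)$. A fixed $x\neq0$ is counted for a fraction $O(\rho/|x|)$ of the directions $v$. Therefore
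\begin{equation}\label{eq:count}
\sum_{\omega}N_\omega\lesssim\rho^{-n/2}\Big(1+\sum_{0<|x|\le C\sqrt\rho}\frac{\rho}{|x|}\Big)\lesssim\rho^{-n/2}+\rho q^d\lesssim N\delta .
\end{equation}
By Cauchy--Schwarz we can fix $z$ so that $\sum_\omega V(\omega)N_\omega^{1/2}\lesssim\Gamma(\log N)^d$.

\paragraph{The fluctuation.} Tile the torus by boxes of side comparable to $s$, and assign each cube to the box that contains its base point. Fix a box and an $\omega\in\mathcal A$, and write $V=V(\omega)$. Consider the bodies $K$ whose boundary meets a cube of this box at a point with normal within $s$ of $\omega$. Let $X(K)$ be the number of points of these cubes in $K$, minus its mean.

Near the box, $\partial K$ is a $C^\alpha$ graph over a ball of radius $O(s)$. The unit ball of $C^\alpha([0,1]^n)$ has $h$-entropy $O(h^{-n/\alpha})$ in the supremum norm \citep{KT59}. After subtracting Taylor polynomials and rescaling, we get a $2^{-j}\delta$-net in our family of graphs with logarithmic size at most
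\[
H_j=C(\log N+2^{jn/\alpha}).
\]

By \eqref{eq:par}, inside any cube the graph lies in a slab with normal $\omega$ and thickness $O(\delta)$. Such a slab holds $O(V)$ points of the cube. Thus $X(K)$ is a sum of at most $N_\omega$ independent centred terms of size $O(V)$. Hoeffding's inequality bounds it by $O(V\sqrt{N_\omega\log N})$ on the net with $j=0$.

Between two graphs at distance $O(2^{-j}\delta)$, a cube has $O(V)$ points, and $O(2^{-j})$ points in expectation. Bernstein's inequality therefore bounds all increments at level $j$ by a constant times
\[
(N_\omega V2^{-j}H_j)^{1/2}+VH_j.
\]
Stop at $2^j\asymp N_\omega^{1/2}$. The remainder is at most the number of points in a strip around a graph of the last net, plus its mean. By the same inequality it is $O(N_\omega^{1/2}+VH_j)$.

With suitable constants, these bounds hold simultaneously for all boxes and all $\omega$ with positive probability. Since $n<\alpha$, they add up to $|X(K)|\lesssim V N_\omega^{1/2}(\log N)^2$. For a given $K$, each $\omega$ arises from $O(1)$ boxes, because the curvature is bounded below. Summing over $\omega$ and using \eqref{eq:mean} gives $\Delta\lesssim\Gamma(\log N)^{d+2}$.

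It remains to obtain exactly $N$ points. For $w=n$, write $N$ as a sum of $O_d(1)$ perfect $d$th powers by the Hilbert--Waring theorem, and superpose the corresponding designs. The result is well spread. For $w=2n-2$, we have $N'\ge N/2$ for large $N$, so we repeat the construction with $N-N'$ and sum a geometric series. \qed

\section{Two wave estimates}\label{app:wave}

From now on $X\lx Y$ means that $X\le C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$. An error is \emph{negligible} if it is $O(N^{-C})$ for every $C$. In particular, a kernel that decays rapidly outside a box can be truncated to the $N^\varepsilon$-dilate of that box with negligible error. We write $e(t)=\exp(2\pi it)$.

Let $(\xi,\tau)$ be dual to $(X,Y)\in\R^n\times\R$. Fix a constant $K_0\ge1$ and put
\[
\mathcal S=\{1/K_0\le|\tau|\le1,\ |\xi|_\infty\le2|\tau|\}.
\]
Let $N^c\le\Lambda\le N^C$. For a symmetric $n\times n$ matrix $T$, let $W_T$ be the Fourier multiplier $e(-\xi^\top T\xi/(2\tau))$. The average $\avg_T$ is over $\|T/\Lambda-I\|\le1/10$.

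We call $-\xi/\tau$ the \emph{slope} of a frequency. Let $\sigma$ run over the numbers $2^j\Lambda^{-1/2}\le1$ with $j\ge0$. A smooth product partition of unity in the slope gives $g=\sum_{a\in\sigma\Z^n}g_{a,\sigma}$, where $g_{a,\sigma}$ has slopes $a+O(\sigma)$. Put
\[
R_{a,\sigma}=\{|X|\le\sigma\Lambda,\ |Y-a\cdot X|\le\sigma^2\Lambda\}.
\]

We use Theorem~1.1 of \citet{GWZ20}. It states that if $F=\sum F_\theta$ on $\R^3$, where the spectra of the $F_\theta$ lie in the sectors of angular width $\Lambda^{-1/2}$ of the $\Lambda^{-1}$-neighbourhood of the truncated light cone, then
\begin{equation}\label{eq:gwz}
\|F\|_4\le C_\varepsilon\Lambda^\varepsilon\Big\|\Big(\sum|F_\theta|^2\Big)^{1/2}\Big\|_4 .
\end{equation}

\begin{lemma}\label{lem:wave}
Let $g$ be a Schwartz function with spectrum in $\mathcal S$, and let $\lambda\ge N^{-C}\|g\|_2$. Suppose that
\begin{equation}\label{eq:size}
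\int_{z+R_{a,\sigma}}|g_{a,\sigma}|^2\lx\lambda^2|R_{a,\sigma}|\qquad\text{for all }z,a,\sigma.
\end{equation}
Then
\begin{enumerate}
\item[(a)] $\avg_T\|W_Tg\|_4^4\lx\lambda^2\|g\|_2^2$;
\item[(b)] $\avg_T\int_{|X|\le C\Lambda}|W_Tg(z+(X,-\tfrac12X^\top T^{-1}X))|^2\,dX\lx\lambda^2\Lambda^n$ for every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\zeta$ be a Schwartz function with compact spectrum such that $|\zeta(T/\Lambda)|\ge1$ on the range of $T$. Integrate over all $T$ with the measure $d(T/\Lambda)$. The region $\|T\|>N^\varepsilon\Lambda$ is negligible.

As a function of $(X_i,Y,T_{ii})$, the product $\zeta W_Tg$ has spectrum within $O(1/\Lambda)$ of the cone $\{(\xi_i,\tau,-\xi_i^2/(2\tau))\}$, which is a linear image of the light cone. After splitting $g$ into $O(1)$ pieces, \eqref{eq:gwz} applies with the other variables frozen. Apply it for $i=1,\dots,n$ in turn, using Khintchine's inequality to pass between square functions and random sums. This gives
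\[
\|\zeta W_Tg\|_4^4\lx\Big\|\sum_aF_a\Big\|_2^2,\qquad F_a=|\zeta W_Tg_{a,\Lambda^{-1/2}}|^2 .
\]

We bound the right side by adapting Lemma~1.4 of \citet{GWZ20}. Put $p_a=\xi+\tau a$. Then
\begin{equation}\label{eq:phase}
-\frac{\xi^\top T\xi}{2\tau}=\xi^\top Ta+\frac\tau2a^\top Ta-\frac{p_a^\top Tp_a}{2\tau}.
\end{equation}
So on the spectrum of $F_a$ we have $|p_a|\lesssim\Lambda^{-1/2}$ and $|\tau|\lesssim1$. The frequency dual to $T$ is within $O(1/\Lambda)$ of the symmetric part of $\xi a^\top+\tau aa^\top/2$.

Define $\widehat{\phi_{a,\sigma}}=\chi(\sigma\Lambda p_a,\sigma^2\Lambda\tau)$, where $\chi$ is a bump equal to one on a large ball. Then $F_a=\sum_\sigma F_a^\sigma$, with $F_a^\sigma=F_a*(\phi_{a,\sigma}-\phi_{a,2\sigma})$. The convolution is in $(X,Y)$, and the second term is omitted for the largest $\sigma$.

For fixed $\sigma$, we claim that the indices $a$ for which $F_a^\sigma$ has a given frequency in its spectrum lie in $O(1)$ cubes of side $\sigma$. This is trivial for the largest $\sigma$. Otherwise, two such indices $a,a'$ satisfy
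\[
|a-a'|\,|p_a+p_{a'}|\lesssim\frac1\Lambda,\qquad |p_a|+\sigma|\tau|\gtrsim\frac1{\sigma\Lambda}.
\]
Suppose $|a-a'|\ge C\sigma$ with $C$ large. Since $2p_a=p_a+p_{a'}+\tau(a-a')$, we get $|\tau||a-a'|\gtrsim1/(\sigma\Lambda)$. Hence $|a+a'+2\xi/\tau|=|p_a+p_{a'}|/|\tau|\lesssim\sigma$, which proves the claim.

Now let $I$ be a cube of side $\sigma$ with centre $a_I$. By \eqref{eq:phase}, the operators $g\mapsto W_Tg_{a,\Lambda^{-1/2}}$, $a\in I$, have kernels concentrated on a common translate of $R_{a_I,\sigma}$. Their multipliers have bounded overlap and involve only $O(1)$ of the pieces $g_{a',\sigma}$. Localization, Plancherel's theorem and \eqref{eq:size} give $\sum_{a\in I}|F_a^\sigma|\lx\lambda^2$ pointwise. Therefore
\[
\Big\|\sum_aF_a\Big\|_2^2\lx\sum_\sigma\sum_I\Big\|\sum_{a\in I}F_a^\sigma\Big\|_2^2\lx\lambda^2\sum_a\|F_a\|_1\lesssim\lambda^2\|g\|_2^2 .
\]

(b) We may take $z=0$. Put $H=T^{-1}$ and $b=-HX$, and let $\tilde g$ be the Fourier transform of $g$ in $Y$. For fixed $\tau$, the kernel of $W_T$ in $X$ is $c_\tau(\det H)^{1/2}e(\tau X^\top HX/2)$, where $c_\tau$ is smooth on $\tau\neq0$ and $|c_\tau|=|\tau|^{n/2}$. It therefore suffices to prove
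\begin{gather*}
\avg_T\int_{|b|\lesssim1}|\mathcal I|^2\,db\lx\lambda^2\Lambda^n,\qquad\text{where}\\
\mathcal I=\iint c_\tau\tilde g(v,\tau)\,e\big(\tau(b\cdot v+\tfrac12v^\top Hv)\big)\,dv\,d\tau .
\end{gather*}
Split the integral smoothly into the ranges $|v|\lesssim\Lambda^{1/2}$ and $|v|\asymp\sigma\Lambda$. For the first range take $\sigma=\Lambda^{-1/2}$. By non-stationary phase, the range $|v|\ge C\Lambda$ is negligible.

Restrict $b$ to a cube of side $\sigma$ with centre $a$. Again by non-stationary phase, only slopes within $N^\varepsilon\sigma$ of $a$ matter. The paraboloid of integration lies in $CR_{a,\sigma}$. By \eqref{eq:size}, we may thus replace $g$ by a function $G$ with spectrum in $|\tau|\asymp1$ and with $\|G\|_2^2\lx\lambda^2\sigma^{n+2}\Lambda^{n+1}$.

On the first range, Cauchy--Schwarz gives $|\mathcal I|^2\lesssim\Lambda^{n/2}\|G\|_2^2\lx\lambda^2\Lambda^n$. On the other ranges, write $H=H_0+kI$ and freeze the trace-free part $H_0$. The map $(v,\tau)\mapsto(\tau v,\tau|v|^2/2)$ is injective, with Jacobian $|\tau|^n|v|^2/2$. Plancherel's theorem in $(b,k)$ gives
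\[
\Lambda\iint|\mathcal I|^2\,db\,dk\lesssim\Lambda(\sigma\Lambda)^{-2}\|G\|_2^2\lx\lambda^2\sigma^n\Lambda^n .
\]
Average over $H_0$, and sum over the $O(\sigma^{-n})$ cubes and over $\sigma$.
\end{proof}

\section{Proof of the lower bounds}\label{app:lower}

Take $w=n$ for Theorem~\ref{thm:spread} and $w=w_1$ for Theorem~\ref{thm:all}. Put
\[
\delta=N^{-\alpha/(d\alpha-w)},\qquad \Gamma=N^{\gamma(w)}=(N\delta^{1-n/\alpha})^{1/2}.
\]
Then $N\delta^d=\delta^{w/\alpha}\to0$. Also $\Gamma=o(N\delta)$, because $n+w<n\alpha$.

Suppose that $N$ is large and that $\Delta=\Delta(P)\le N^{-\varepsilon_0}\Gamma$ for a fixed $\varepsilon_0>0$. Choose $\eta>0$ small in terms of $\varepsilon_0$, $d$ and $\alpha$, and put $\theta=1-2\eta$. We derive a contradiction.

\subsection{Two consequences of small discrepancy}

Let $n_r(p)$ be the number of design points within distance $r$ of $p$, including $p$. For a large constant $C_0$, put $n_r^*(p)=n_r(p)$ if $n_r(p)>C_0Nr^d$, and $n_r^*(p)=0$ otherwise.

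\begin{lemma}\label{lem:beck}
For $r\le1$ we have $\sum_{p\in P}n_r^*(p)\lesssim\Delta^2/r$.
\end{lemma}

\begin{proof}
For the ball $B_t$ of radius $t$ and $|k|\ge1$, we have $\int_1^2|\widehat{1_{B_t}}(k)|^2dt\gtrsim|k|^{-d-1}$ \citep{B87,BC87}. So Parseval's identity gives $\sum_{k\ne0}|\hat\nu(k)|^2|k|^{-d-1}\lesssim\Delta^2$.

Take a Schwartz function $\phi\ge0$ with compact spectrum and $\phi\ge1$ on $B_2$. Then $G=\nu*\phi(\cdot/r)$ satisfies $\int G^2\lesssim r^{d-1}\Delta^2$ over the torus. Suppose that $n_r^*(p)>0$ and $|z-p|\le r$. Then $2G(z)$ is at least $n_r(p)$, and also at least the number of points within $r$ of $z$. Hence $r^d\sum_pn_r^*(p)\lesssim\int G^2$.
\end{proof}

Next let $s$ be small and $\rho\le s^\alpha$. Put $u=\rho/s$ and $\Lambda=s^2/\rho$. For $T$ in the range of $\avg_T$, put $H=\Lambda T^{-1}$. A linear image of one fixed smooth body of positive curvature has upper boundary $y=-x^\top Hx/2$ over $|x|\le2$.

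Let $\chi\ge0$ be a bump on $\R^n$ that equals one on $|v|\le10n$, and let $c>0$ be small. For $t\in Cs\Z^n$ with $|t|\le1/2$, define the disjoint caps
\[
S_t=\{0<y+\tfrac12x^\top Hx\le c\rho\,\chi((x-H^{-1}t)/s)\}.
\]
Adding any subfamily of them to the body gives a member of $\mathcal K$. As in \citet{S75}, we choose the subfamilies according to sign. For all $z$ and all orthogonal $O$, this gives
\begin{equation}\label{eq:caps}
\sum_t|\nu(z+OS_t)|\le2\Delta .
\end{equation}
Fix a $t$ for which the average of $|\nu(z+OS_t)|$ over $z,O,T$ is $O(\Delta s^n)$. Define
\[
\Phi_O(X,Y)=O(uX,\ \rho Y-u\,t\cdot X),\qquad
\langle F\rangle=u^n\rho\,\avg_O\avg_T\int_{\Phi_O^{-1}[-1,2]^d}F .
\]
Let $\hat\psi_0$ be a real even bump that equals one on $\mathcal S$ and is supported in the set $\{1/(2K_0)\le|\tau|\le2,\ |\xi|_\infty\le4|\tau|\}$. Let $f$ be the convolution of $\psi_0$ with the counting measure of $\Phi_O^{-1}P$.

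\begin{lemma}\label{lem:L1}
We have $\langle|W_Tf|\rangle\lesssim\Delta\rho^{n/2}$. Moreover, $W_T\psi_0$ decays rapidly, at unit scale, away from the set $\{|X|\le C\Lambda,\ Y=-X^\top T^{-1}X/2\}$.
\end{lemma}

\begin{proof}
The set $\Phi_O^{-1}OS_t$ is a translate of $S=\{0<Y+X^\top T^{-1}X/2\le c\chi(X/\Lambda)\}$. Complete the square at $X=T\xi/\tau$ and apply stationary phase. On the support of $\hat\psi_0$,
\[
\widehat{1_S}(\xi,\tau)=\Lambda^{n/2}e(-\xi^\top T\xi/(2\tau))\,\beta_T(\xi,\tau),
\]
where all derivatives of $\beta_T$ are uniformly bounded. Its leading term has modulus comparable to $|\int_0^ce(-\tau y)dy|\asymp1$, and the remainder is $O(1/\Lambda)$. So $W_T\psi_0=\Lambda^{-n/2}1_S*k_T$, with $k_T$ bounded in the Schwartz class. Since $\psi_0$ annihilates Lebesgue measure, $\langle|W_Tf|\rangle\lesssim\Lambda^{-n/2}\Delta s^n=\Delta\rho^{n/2}$.
\end{proof}

\subsection{Choice of scale}

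For $\rho\ge\delta$, define the increasing function
\[
s(\rho)=\max\big\{\rho^{1/\alpha},\ (N\rho^d(\rho/\delta)^{-\theta})^{1/n}\big\}.
\]
The \emph{$\rho$-content} of a subset of the torus is the infimum of $\sum r_i(r_i+s(\rho))^n$ over its covers by balls of radii $r_i\ge\rho$. It is subadditive and increases with $\rho$. Let $E(\rho,m)$ be the minimum of $\sum_{p\in P\setminus Z}n_\rho^*(p)$ over all $Z\subset P$ of $\rho$-content at most $m$.

For a small constant $m_0$ we have $E(\delta,m_0)\ge N/2$. Otherwise, since $n_\delta^*\ge1$ on $P$, more than half of the points would lie in a set of $\delta$-content at most $m_0$. Take $\rho=\delta$ and $s=s(\delta)=\delta^{1/\alpha}$ in \eqref{eq:caps}. A translate of $S_t$ meets that set only for a fraction $O(m_0)$ of the translations. Integrating over the remaining translations gives $\int|\nu(z+S_t)|dz\ge N|S_t|/4$. Hence $\Delta\gtrsim N\delta$, which is false.

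\begin{lemma}\label{lem:select}
There are $\rho=x\delta$ with $x\ge1$, numbers $E,M\ge1$ and $0<m\le1$, and sets $Q,Z\subset P$ with the following properties.
\begin{enumerate}
\item[(i)] $Nx^\theta\lx E\lx\Delta^2/\rho$, $\ Em\gx N^{1-2\eta}x^\theta$, and $E\lx M|Q|\lx E$. In the well-spread case, $x\lx1$.
\item[(ii)] The $\rho$-content of $Z$ is $\lx mN^{-\eta}$. The number of ordered pairs in $P\setminus Z$ at distance at most $\rho$, including equal pairs, is $\lx EN^{\eta-\eta^2}+N^2\rho^d$.
\item[(iii)] Every $p\in Q$ is farther than $\rho$ from $Z$. It satisfies $n_\rho(p)\ge M$, and $n_r(p)\lesssim M(r/\rho)^{1-\eta}+Nr^d$ for $r\ge\rho$.
\item[(iv)] Every ball of radius $r\ge\rho$ contains $\lx E\,r(r+s(\rho))^n/(Mm)$ points of $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Maximize $E(\rho,m)m^{1-\eta}(\rho/\delta)^{-\theta}$ over $\rho=2^i\delta\le1$ and $m=2^{-j}m_0$, with $i,j\ge0$. Let $(\rho_1,m)$ be a maximizer, and put $E=E(\rho_1,m)$. The maximum is $\gtrsim N$ and $E\lesssim N^2$, so $m\gtrsim N^{-2}$.

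Together with Lemma~\ref{lem:beck}, this gives the first three inequalities of (i) at scale $\rho_1$. In the well-spread case $n_r^*\lesssim1$ if $C_0$ is large, so $E\lesssim N$ and $\rho_1\lesssim\delta$.

By maximality, there is a set $Z$ of $\rho_1$-content at most $mN^{-\eta}$ with $\sum_{p\notin Z}n^*_{\rho_1}(p)\lesssim EN^{\eta-\eta^2}$. Likewise, for each dyadic $r\in[\rho_1,1]$ there is a set $Z_r$ of $r$-content at most $m/(C\log N)$ with
\begin{equation}\label{eq:Zr}
\sum_{p\notin Z_r}n_r^*(p)\lesssim E(r/\rho_1)^\theta\log N.
\end{equation}
Delete from $P$ all the sets $Z_r$ and all points within $\rho_1(\log N)^{4/\eta}$ of $Z$. Also delete every ball of radius $r\ge\rho_1$ in which the sum of $n^*_{\rho_1}$ over $P\setminus Z_{\rho_1}$ exceeds
\[
C'(E/m)\,r(r+s(\rho_1))^n\log N.
\]
By \eqref{eq:Zr} and the Vitali covering lemma, the deleted set has $\rho_1$-content at most $m$ when $C$ and $C'$ are large. So the sum of $n^*_{\rho_1}$ over the remaining points is at least $E$.

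By pigeonholing, the remaining points include a set $Q_1$ on which $n^*_{\rho_1}\asymp M_1$, with $E/\log N\lesssim M_1|Q_1|\lesssim E\log N$. By \eqref{eq:Zr} and Markov's inequality, half of $Q_1$ satisfies
\[
n_r^*(p)\lesssim M_1(r/\rho_1)^\theta(\log N)^3\qquad\text{for all dyadic }r\in[\rho_1,1].
\]
For each such $p$, choose the $r$ that maximizes $n_r^*(p)r^{\eta-1}$. It satisfies $r\lesssim\rho_1(\log N)^{3/\eta}$. Pigeonhole once more to get a set $Q$ on which this $r$ has a common value $\rho$ and $M\le n_\rho^*<2M$. This gives (iii).

The ratios $\rho/\rho_1$, $M/M_1$ and $|Q_1|/|Q|$ are at most powers of $\log N$. Passing from $\rho_1$ to $\rho$ multiplies the number of close pairs by $O((\rho/\rho_1)^d)$, by Cauchy--Schwarz on a grid of small cubes. The other assertions follow.
\end{proof}

By (i) and the assumption on $\Delta$, for small $\eta$ we have
\begin{equation}\label{eq:x}
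x^2\le N^{-\varepsilon_0}\delta^{-n/\alpha}.
\end{equation}
Note that $N\rho^dx^{-\theta}=\delta^{w/\alpha}x^{n+2\eta}$, and that either $w\ge n^2/2$ or $x\lx1$. It follows that $s(\rho)\le N^{-c}$ for some $c>0$.

With a small constant $c_1$ to be chosen, put
\begin{gather*}
s=\max\big\{s(\rho),\,(N\rho^d/(c_1M))^{1/n}\big\},\qquad A=Nu^n\rho=N\rho^d/s^n,\\
L=\min\{\Lambda^{1/2},(c_1M/A)^{1/n}\},\qquad \mathcal E=u^n\rho E=AE/N,\qquad\lambda^2=\mathcal E/m,
\end{gather*}
where $u=\rho/s$ and $\Lambda=s^2/\rho$ as before. Since $M\gx E/N\gx x^\theta$, we have $s\lx s(\rho)$. Also $L\ge1$, $\Lambda\ge s^{2-\alpha}$ is a positive power of $N$, and
\begin{equation}\label{eq:A}
\min(x^\theta,N\rho^{d-n/\alpha})\lx A\le x^\theta,\qquad A^2\lx\mathcal E\le\lambda^2 .
\end{equation}

\subsection{A test function}

Take an even Schwartz function $b\ge0$ on $\R$ with spectrum in $[-1,1]$ and $b\ge1$ on $[-2,2]$. Take a real even Schwartz function $b_1$ with $\hat b_1=1$ on $[-1,1]$. Put
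\[
\psi(X,Y)=\big(b-b*K_0^{-1}b_1(\cdot/K_0)\big)(Y)\prod_{i=1}^nb\Big(\frac{X_i}{4K_0}\Big).
\]
For $a\in L^{-1}\Z^n\cap[-1,1]^n$, let $\psi_a(X,Y)=\psi(X/L,Y-a\cdot X)$. The spectrum of $\psi_a$ lies in $\mathcal S$, with slopes within $1/(4L)$ of $a$ in each coordinate. So these spectra are disjoint.

Represent $Q$ in $[0,1)^d$. For $p\in Q$ and any design point $p'$, write $(X,Y)=\Phi_O^{-1}(p'-p)$. For $h\ge1$, the conditions $|X|\le\ell$ and $|Y-a\cdot X|\le h$ force $|p'-p|\lesssim\ell u+h\rho$. They also place $p'-p$ in a slab of thickness $O(h\rho)$ whose normal is uniformly distributed with $O$. This has probability $O(\min(1,h\rho/|p'-p|))$.

Now sum over dyadic distances. By (iii) and (iv), the expected number of such $p'$ is
\begin{equation}\label{eq:slab}
\lesssim Mh^{1-\eta}+Ah(\ell+hs)^n\ \text{ in }P,\qquad
\lx\frac{E\,h\rho\,(\ell u+h\rho+s)^n}{Mm}\ \text{ in }Q.
\end{equation}

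Call $(p,a)$ \emph{good} for $O$ if
\begin{equation}\label{eq:g1}
\sum_{p'}\Big(1+\frac{|X|}{K_0L}+\frac{|Y-a\cdot X|}{K_0}\Big)^{-2d}\le c_2K_0M,
\end{equation}
where the sum is over the periodic design, and if for every $\sigma$
\begin{equation}\label{eq:g2}
\sum_{p'\in Q}\Big(1+\frac{|X|}{\sigma\Lambda}+\frac{|Y-a\cdot X|}{\sigma^2\Lambda}\Big)^{-2d}\lx\frac{\lambda^2|R_{a,\sigma}|}{\sigma^nM}.
\end{equation}
The subtracted part of $\psi_a$ is bounded by $C/K_0$ times the summand in \eqref{eq:g1}. We fix $c_2=1/(2C)$.

By \eqref{eq:slab}, the left side of \eqref{eq:g1} has expectation $O(MK_0^{1-\eta}+c_1MK_0^d)$. The left side of \eqref{eq:g2} has expectation $\lx E\sigma^2s^{n+2}/(Mm)$, which is comparable to its right side. Choose $K_0$ large and then $c_1$ small. By Markov's inequality, each pair $(p,a)$ is good with probability at least $1/2$. Define
\[
g=L^{-n}\sum_{(p,a)\text{ good}}\psi_a(\cdot-\Phi_O^{-1}p).
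\]

By \eqref{eq:g1}, any translate of $\{|X|\le L,\ |Y-a\cdot X|\le1\}$ contains $O(M)$ of the points $\Phi_O^{-1}p$ for which $(p,a)$ is good. So for fixed $a$, any sum of $j$ of the corresponding translates of $\psi_a$ has supremum $O(M)$ and squared $L^2$ norm $O(ML^nj)$. Orthogonality in $a$ gives
\begin{equation}\label{eq:gl2}
u^n\rho\,\|g\|_2^2\lesssim u^n\rho M|Q|\lx\mathcal E .
\end{equation}

We next verify \eqref{eq:size}. If $\sigma\ge1/L$, then $g_{a',\sigma}$ involves $O((\sigma L)^n)$ values of $a$. On $z+R_{a',\sigma}$, only the terms centred in $z+N^\varepsilon R_{a',\sigma}$ matter. For each $a$, their number is bounded by \eqref{eq:g2} applied at any one of them. The computation that gave \eqref{eq:gl2} now yields \eqref{eq:size}.

If $\sigma<1/L$, then $L<\Lambda^{1/2}$ and only $O(1)$ values of $a$ occur. The slope projections on $\mathcal S$ have kernels of bounded $L^1$ norm. So $|g_{a',\sigma}|\lesssim M/L^n\lesssim A\lx\lambda$ by \eqref{eq:A}.

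\subsection{Conclusion of the proof}

Define $f'$ like $f$, with $P\setminus Z$ in place of $P$. Let $(p,a)$ be good. The at least $M$ points within $\rho$ of $p$ lie in $P\setminus Z$ and satisfy $|X|\le1$ and $|Y-a\cdot X|\le2$. With \eqref{eq:g1}, this shows that $\psi_a(\Phi_O^{-1}(p'-p))$ sums to at least $M/2$ over the periodic set $P\setminus Z$.

The multiplier of $W_T$ has modulus one, and $W_Tg$ is negligible outside $\Phi_O^{-1}[-1,2]^d$. Hence
\begin{equation}\label{eq:corr}
\big|\langle W_Tf'\,\overline{W_Tg}\rangle\big|\gtrsim u^n\rho M|Q|\gx\mathcal E.
\end{equation}

For $k\in\Z^d$, the factor $\hat\psi_0(\Phi_O^\top k)$ vanishes unless $|k|\asymp1/\rho$. In that case it is nonzero with probability $O(s^n)$. Parseval's identity gives
\begin{equation}\label{eq:noise}
\langle|W_Tf'|^2\rangle\lesssim(u^n\rho)^2s^n\sum_{|k|\lesssim1/\rho}\Big|\sum_{p\in P\setminus Z}e(k\cdot p)\Big|^2\lx\mathcal EN^{\eta-\eta^2}.
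\end{equation}
For the last step, a Fej\'er kernel bounds the sum over $k$ by $O(\rho^{-d})$ times the number of pairs in (ii). We also used $u^n\rho s^n=\rho^d$ and $N^2\rho^d\le NA\lx E$.

By (ii), after subdividing large balls, $Z$ is covered by balls of radii $r_i\in[\rho,s]$ with $\sum r_is^n\lx mN^{-\eta}$. Only $O(1)$ periodic copies of each ball matter. Let $z_i$ be the preimages of their centres under $\Phi_O$. By Lemma~\ref{lem:L1}, $W_T(f-f')$ is negligible outside the union $\Omega$ of the sets
\[
z_i+\big\{|X|\le C\Lambda,\ |Y+\tfrac12X^\top T^{-1}X|\le N^\varepsilon r_i/\rho\big\}.
\]
Let $\Omega'$ be the set where $|W_Tg|>N^{\eta/2}\lambda$. Parts (b) and (a) of Lemma~\ref{lem:wave}, with \eqref{eq:gl2}, give
\[
\langle1_\Omega|W_Tg|^2\rangle\lx\lambda^2\sum_i r_is^n\lx\mathcal EN^{-\eta},\qquad
\langle1_{\Omega'}|W_Tg|^2\rangle\le\frac{\langle|W_Tg|^4\rangle}{N^\eta\lambda^2}\lx\mathcal EN^{-\eta}.
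\]
By \eqref{eq:noise} and Cauchy--Schwarz, $\Omega\cup\Omega'$ contributes $\lx\mathcal EN^{-\eta^2/2}$ to \eqref{eq:corr}. Elsewhere we may replace $f'$ by $f$, and Lemma~\ref{lem:L1} gives $\mathcal E\lx N^{\eta/2}\lambda\,\Delta\rho^{n/2}$. Thus
\[
\Delta^2\rho^n\gx N^{-\eta}\mathcal Em\gx N^{-3\eta}Ax^\theta.
\]
By \eqref{eq:A}, this means that
\[
\Delta^2\gx N^{-C\eta}\min\big\{N\rho^{1-n/\alpha},\ x^{2-n}\delta^{-n}\big\}.
\]

The first term in the minimum is at least $\Gamma^2$, because $\rho\ge\delta$ and $\alpha>n$. For the second term, suppose first that $n\le2$ or that we are in the well-spread case. Then $w=n$, $\Gamma^2=\delta^{-n}$ and $x^{2-n}\gx1$. In the remaining case $n\ge3$ and $w=n^2/2$, and \eqref{eq:x} gives
\[
x^{2-n}\delta^{-n}\ge\delta^{-n+n(n-2)/(2\alpha)}=\Gamma^2.
\]
So in every case $\Delta^2\gx N^{-C\eta}\Gamma^2$, with $C$ independent of $\eta$. For small $\eta$ and large $N$, this contradicts $\Delta\le N^{-\varepsilon_0}\Gamma$. \qed

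\end{document}
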